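\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Pa}{{\mathbb{P}}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\oZ}{\overline{\Z}}
\newcommand{\oE}{\overline{E}}
\newcommand{\oF}{\overline{F}}
\newcommand{\oL}{\overline{L}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Fh}{{\mathcal F}}
\newcommand{\Gh}{{\mathcal G}}
\newcommand{\Lh}{{\mathcal L}}
\newcommand{\Mh}{{\mathcal M}}
\newcommand{\Nh}{{\mathcal N}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\emm}{\mathfrak{m}}
\newcommand{\ea}{\mathfrak{a}}
\newcommand{\eB}{\mathfrak{B}}
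\newcommand{\eX}{{\mathfrak X}}
\newcommand{\eY}{{\mathcal Y}}
\newcommand{\eZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newenvironment{rem}{\noindent {\bf Remark}}{}
\newenvironment{proof}{\noindent {\bf Proof}}{\mbox{}\hfill$\Box$\medskip}

\begin{document}
\title{Vector bundles on $p$-adic curves and the denominators of parallel transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\section{Introduction}
In \cite{dw1} Deninger and Werner constructed a parallel transport along \'etale paths for vector bundles with strongly semistable reduction of degree zero on a smooth projective curve $X$ over $\oQ_p$. This transport is integral: it respects the lattices which the given model of the bundle defines in its fibres. The main theorem of \cite{dw2} extends the transport $\rho_E$ to the category $\eB^0_X$ of bundles $E$ which acquire such a reduction on some ramified covering. The lattice which is respected then lives on that covering, and the theorem does not say how large $\rho_E(\gamma)$ can be with respect to a model of $E$ on $X$ itself.

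The purpose of this paper is to answer this question under the assumption of ordinary instead of strong semistability. Let $\Eh$ be a vector bundle of rank $r$ on a semistable model of $X$, with generic fibre $E$. Assume that its reduction is semistable of degree zero on every normalized component of the special fibre, and that it remains so after $n \ge 0$ Frobenius pullbacks. We prove that $E$ lies in $\eB^0_X$ and that
\[
(\zeta_{p^{n+1}} - 1)^{r-1} \, \rho_E (\gamma) (\Eh_x) \subset \Eh_{x'}
\]
for every \'etale path $\gamma$ from $x$ to $x'$. Here $\zeta_{p^{n+1}}$ is a primitive $p^{n+1}$-th root of unity. Thus the denominators divide $p^{(r-1)/(p-1)}$ as soon as the reduction is semistable, whatever the genus, the degeneration and the field of definition may be. Letting $n$ tend to infinity one recovers the integrality in \cite{dw1}. We also prove that the bound is attained for every $p$, every $r$ and every $n$. These statements form theorem \ref{main}.

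It follows that a congruence between two bundles yields a congruence between their representations, with an explicit loss. For instance, if everything is defined over a field of absolute ramification index $e$ with $e(r-1) < p-1$, then the semisimplified residual representation depends only on the special fibre of $\Eh$.

For the bound we compare $\Eh$ with the largest sublattice preserved by the transport. If their elementary divisors have a large gap, then Galois invariance forces a certain subbundle of the reduction to descend from the covering, and semistability leads to a contradiction. The extremal examples come from the congruence relation on a Shimura curve in rank two, and from a cycle of $r-1$ such examples in rank $r$.

Since we do not assume that $E$ lies in $\eB^0_X$, we also have to show that the transport exists. This is done in sections 3 and 4 for all semistable bundles of degree zero, as predicted by conjecture 6 of \cite{dw2}. That conjecture goes back to a question of Faltings \cite{fa}. Xu \cite{xu} proved that a bundle comes from a representation in Faltings' correspondence precisely when it has potentially strongly semistable reduction of degree zero. Examples were studied by Hahn and Werner \cite{hw}, and the theory was extended to higher dimensions in \cite{dw3} and \cite{wu}. Heuer and Xu \cite{hx} showed that coming from a representation is an open condition. For zero Higgs field, lemma \ref{cong} below is a quantitative statement of this kind. Xu and Zhu \cite{xz} treat non-zero nilpotent Higgs fields in rank two and record the case of vector bundles as open.

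Several ideas are borrowed. The local estimates follow the method of Tate \cite{ta} and Sen \cite{sen}. An approximation with error $O(p^{-m})$ as in lemma \ref{desc}, iii) was proved for local fields by Le Borgne \cite{lb}, and the shape of our bound recalls the estimates of Dwork and Robba \cite{dr}. The passage from boundedness over a finite field to Frobenius periodicity is due to Lange and Stuhler \cite{ls}. It also underlies the work of Lan, Sheng and Zuo \cite{lsz}, who attach representations in characteristic $p$ to semistable objects over an unramified base. Proposition \ref{apriori} plays the role of the $C^0$-estimate of Uhlenbeck and Yau \cite{uy}. The rank two bundle in characteristic $p$ used in section 5 is obtained as in Joshi and Pauly \cite{jp}.

The last section carries the bound over to the representations of the central extension $\Gamma_r$ which \cite{dw2} attaches to bundles of arbitrary slope.

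\section{Vector bundles with semistable reduction}
Let $\eo$ be the ring of integers of $\C_p$, with maximal ideal $\emm$ and residue field $k = \overline{\F}_p$. We normalize $|p| = p^{-1}$, fix compatible elements $p^t \in \oQ_p$ for $t \in \Q$, and put
\[
\kappa_n = \frac{1}{p^n (p-1)} \; , \quad \mbox{so that} \quad |\zeta_{p^{n+1}} - 1| = p^{-\kappa_n} \; .
\]
The absolute Frobenius is denoted by $\Fr$. For a matrix $M$ we write $\Phi(M)$ for the matrix of the $p$-th powers of its entries.

Let $X$ be a smooth, projective and connected curve of genus $g$ over $\oQ_p$, and let $\eX$ be a projective semistable model of $X$ over $\oZ_p$. By a {\it component} of $\eX_k$ we mean the normalization of an irreducible component.

\begin{defn}
A vector bundle $\Eh$ on $\eX_{\eo}$ is called $n$-semistable if $\Fr^{n*} (\Eh|_C)$ is semistable for every component $C$ of $\eX_k$. It is called $n$-semistable of degree zero if in addition all $\Eh|_C$ have degree zero.
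\end{defn}

Let $\Eh$ be a vector bundle on $\eX_{\eo}$ with generic fibre $E$. For $x \in X(\C_p)$ we give $E_x$ the norm $\| \; \|$ with unit ball $\Eh_x$. If $E$ lies in $\eB^0_X$, we set
\[
\delta (\Eh) = \sup_{\gamma} \, \log_p \| \rho_E (\gamma) \| \; ,
\]
where $\gamma$ runs over all \'etale paths in $X$ and $\log_p$ is the real logarithm to the base $p$.

\begin{theorem} \label{main}
i) If $\Eh$ has rank $r$ and is $n$-semistable of degree zero, then $E$ lies in $\eB^0_X$ and
\[
\delta (\Eh) \le \frac{r-1}{p^n (p-1)} \; .
\]
ii) For every prime $p$ and all $r \ge 1$ and $n \ge 0$ there exist $X$, $\eX$ and $\Eh$ as in i) and a closed \'etale path $\gamma$ with $\| \rho_E (\gamma) \| = p^{(r-1) \kappa_n}$. If $r \le p$, there is also an example with $\delta(\Eh) = (r-1)\kappa_n$ in which $\eX$ is smooth.
\end{theorem}

We first recall what is needed from \cite{dw1} and \cite{dw2}. A {\it covering} is a morphism $\alpha : \eY \to \eX$ from a semistable model of a smooth, projective and connected curve $Y$ whose generic fibre is finite. It is called Galois if its generic fibre is. A {\it lattice} in $E$ is a vector bundle $\Nh$ on some $\eY_{\eo}$ together with an identification of its generic fibre with $\alpha^* E$. Any model of a finite cover of $X$ is dominated by a covering, and so are finitely many of them (\cite{dw1}, corollary 3). We do not distinguish between a lattice and its pullbacks. Since $\eY_k$ is reduced, an inclusion of lattices can be tested either at the generic points of $\eY_k$ or on the fibres in all $y \in Y(\C_p)$.

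We call a lattice {\it flat} if it is strongly semistable of degree zero on all components. By \cite{dw2}, theorem 3, the bundle $E$ lies in $\eB^0_X$ if and only if it has a flat lattice. The following facts are contained in \cite{dw1}, theorem 17, in the construction of the transport in \cite{dw1}, section 3, and in \cite{dw2}, theorem 10 and its proof.
\begin{enumerate}
\item[(P1)] For every $a > 0$ a flat lattice becomes trivial modulo $p^a$ on some covering.
\item[(P2)] The transport along a path from $y$ to $y'$ in $Y$ maps the fibre $\Nh_y$ of a flat lattice onto $\Nh_{y'}$. If $\Nh$ is trivial modulo a non-zero ideal $\ea \subset \emm$, then modulo $\ea$ this map is the one given by the trivialization.
\item[(P3)] The transport is compatible with tensor operations and pullbacks, and every \'etale path in $X$ lifts to $Y$.
\end{enumerate}

\begin{lemma} \label{max}
Assume that $E$ lies in $\eB^0_X$ and put $\delta = \delta (\Eh)$.

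i) If $\Nh$ is a flat lattice with $p^c \Eh \subset \Nh \subset \Eh$, then $\delta \le c$.

ii) The supremum defining $\delta$ is attained. On some Galois covering there is a lattice $\Nh$ with trivial special fibre and $p^{\delta} \Eh \subset \Nh \subset \Eh$, such that $\Nh_y$ depends only on $\alpha (y)$ and such that $H^0 (\eY_k , \Nh_k) \to H^0 (\eY_k , \Eh_k)$ is injective.
\end{lemma}

\begin{proof}
Part i) follows from (P2) and (P3). For ii) choose a flat lattice $\Nh_0$ with $p^b \Eh \subset \Nh_0 \subset \Eh$ for some integer $b \ge 1$, and a Galois covering on which $\Nh_0$ is trivial modulo $p^{b+1}$. Cover $\eY_k$ by finitely many affine open sets $U \subset \eY_{\eo}$ on which the trivialization lifts to a basis of $\Nh_0$. The transition matrices and the matrices of the transport are congruent to $1$ modulo $p^{b+1}$. Such matrices preserve every lattice $\Lambda$ between $\eo^r$ and $p^{-b} \eo^r$ and act trivially on $\Lambda / \emm \Lambda$. Hence $\Eh_y$ corresponds to a well defined lattice $\Lambda_y$ of this kind, and the norm of the transport from $y$ to $y'$ is $p^c$ for the least $c$ with $p^c \Lambda_y \subset \Lambda_{y'}$.

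On $U$ write the matrix of the inclusion $\Nh_0 \subset \Eh$ modulo $p^b$ as $\sum_{i=1}^s f_i M_i$, where the $M_i$ are constant and the functions $f_i$ have linearly independent reductions. Choose $y_1 , \ldots , y_s \in U(\eo)$ such that $\det (f_i (y_j))$ is a unit. Then $\bigcap_j \Lambda_{y_j} \subset \Lambda_y$ for all $y \in U(\eo)$. Therefore $\Lambda = \bigcap_y \Lambda_y$ is already the intersection of finitely many $\Lambda_y$. Dually $\sum_y \Lambda_y$ is a finite sum. It follows that $\delta$ is attained and that $p^{\delta} \Lambda_y \subset \Lambda$ for all $y$.

The modules $\Lambda \otimes \Oh_U$ glue to a lattice $\Nh$ with $\Nh_k = \Lambda \otimes \Oh_{\eY_k}$. Its fibre $\Nh_y$ consists of the vectors all of whose transports are integral, so it depends only on $\alpha(y)$. An element of $\Lambda$ which maps to zero in $\Eh_k$ lies in every $\emm \Lambda_y$, and hence in $\emm \Lambda$.
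\end{proof}

In particular $\delta (\Eh) = 0$ holds if and only if $\Eh$ itself is flat.

\begin{lemma} \label{cong}
Let $\Eh$ and $\Eh'$ be vector bundles on $\eX_{\eo}$ with $E$ in $\eB^0_X$. Let $i \ge 0$ be an integer and $a > 0$ a rational number, where $a \le 1$ if $i > 0$. Assume that $\Eh' / p^a \cong \Fr^{i*} (\Eh / p^a)$ and that $\delta' := p^i \delta (\Eh) < a$. Then $E'$ lies in $\eB^0_X$ and $\delta (\Eh') \le \delta'$. For $i = 0$ the bundles $E$ and $E'$ have flat lattices which are isomorphic modulo $p^{a - \delta'}$.
\end{lemma}

\begin{proof}
Take $\Nh$ from lemma \ref{max}. In local bases let $e_{UV}$ and $n_{UV}$ be the transition matrices of $\Eh$ and $\Nh$, and let $M_U$ be the matrix of the inclusion, so that $e_{UV} M_V = M_U n_{UV}$. The bundle $\Eh'$ has transition matrices $e'_{UV} \equiv \Phi^i (e_{UV})$ modulo $p^a$. The matrix $M^*_U = p^{\delta(\Eh)} M_U^{-1}$ is integral, and $\Phi^i (M_U) \Phi^i (M^*_U) \equiv p^{\delta'}$ modulo $p^a$. Hence $p^{\delta'} \Phi^i (M_U)^{-1}$ is integral near the special fibre, and
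\[
\Phi^i (M_U)^{-1} e'_{UV} \Phi^i (M_V) \equiv \Phi^i (n_{UV}) \quad \mbox{modulo} \; p^{a - \delta'} \; .
\]
Thus the matrices $\Phi^i (M_U)$ define a lattice $\Nh'$ with $p^{\delta'} \Eh' \subset \Nh' \subset \Eh'$ which is isomorphic to $\Fr^{i*} \Nh$ modulo $p^{a - \delta'}$. In particular it is flat.
\end{proof}

\begin{proof} {\bf of theorem \ref{main}, i)}
A subbundle of $E$ extends to a subbundle of the pullback of $\Eh$ to a semistable model of $X$ dominating $\eX$. Its degree is the sum of its degrees on the components, so it is not positive. Hence $E$ is semistable, and it lies in $\eB^0_X$ by theorem \ref{exist}, whose proof does not use the present theorem.

Let $\Nh$ and $\eY$ be as in lemma \ref{max}, ii). At the generic point of a component $D$ of $\eY_k$ there are a basis $e_1 , \ldots , e_r$ of $\Eh$ and rational numbers $0 \le \lambda_1 (D) \le \ldots \le \lambda_r (D)$ such that the $p^{\lambda_i(D)} e_i$ form a basis of $\Nh$. Put $P_0 = 0$ and
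\[
P_j = \min_D \, (\lambda_1 (D) + \ldots + \lambda_j (D)) \; .
\]
Dividing the $j$-th exterior power of the inclusion by $p^{P_j}$ we get a morphism $\varphi_j : \bigwedge^j \Nh \to \bigwedge^j \Eh$. It is non-zero exactly on those components where the minimum is attained.

The injectivity in lemma \ref{max} gives $P_1 = 0$. The source and the target of $\varphi_r$ have degree zero on all components, and $\eY_k$ is connected. So $\varphi_r$ is an isomorphism, and $\max_D \lambda_r (D) = P_r - P_{r-1}$. By lemma \ref{max} this maximum equals $\delta (\Eh)$. It therefore suffices to prove
\begin{equation} \label{second}
P_{j+1} - 2 P_j + P_{j-1} \le \kappa_n \quad \mbox{for} \; 1 \le j \le r-1 \; .
\end{equation}
Suppose that \eqref{second} fails for some $j$, and let $D$ be a component on which $\varphi_j$ is non-zero. Then $\lambda_{j+1} (D) \ge P_{j+1} - P_j$ and $\lambda_j (D) \le P_j - P_{j-1}$, so that
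\[
t := \lambda_{j+1} (D) - \lambda_j (D) > \kappa_n \; .
\]
Let $S \subset \Eh|_D$ be the subbundle spanned generically by $e_1 , \ldots , e_j$, and let $W_D \subset \Nh|_D$ be the subbundle spanned generically by the $p^{\lambda_i (D)} e_i$ with $i > j$. On $D$ the map $\varphi_j$ factors as
\begin{equation} \label{factor}
\textstyle \bigwedge^j \Nh|_D \longrightarrow \det (\Nh|_D / W_D) \longrightarrow \det S \longrightarrow \bigwedge^j \Eh|_D \; .
\end{equation}

We claim that $\deg S \le 0$. This is clear if $\alpha$ contracts $D$, since then $\Eh|_D$ is trivial. Otherwise $D$ maps onto a component $C$ of $\eX_k$. At the generic point of $D$ the image of $\varphi_j$ modulo $p^t$ is the direct summand generated by $e_1 \wedge \ldots \wedge e_j$. Since $\Nh_y$ depends only on $\alpha(y)$, this summand is stable under the decomposition group of $D$. Take the Pl\"ucker coordinates of $e_1 \wedge \ldots \wedge e_j$ with respect to a basis of $\Eh$ at the generic point of $C$, scaled to be integral with one of them equal to $1$. They are invariant modulo $p^t$ under the decomposition group. By lemma \ref{ax} below the $p^n$-th powers of their reductions lie in $k(C)$. Hence $\Fr^{n*} S$ is the pullback of a subbundle of the semistable bundle $\Fr^{n*} (\Eh|_C)$, and the claim follows.

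As $\Nh|_D$ is trivial, the line bundle $\det (\Nh|_D / W_D)$ has degree $\ge 0$, with equality only if $W_D$ is constant. So $W_D$ is constant, and the middle map in \eqref{factor} is an isomorphism. In particular $\varphi_j$ vanishes nowhere on $D$, and the argument applies to all components meeting $D$. By connectedness it applies to all components. The fibre of $W_D$ in a point is determined by the value of $\varphi_j$ in this point. Therefore all $W_D$ come from one subspace of $H^0 (\eY_k , \Nh_k)$ of dimension $r - j > 0$. Since $\lambda_{j+1} (D) > 0$ for all $D$, this subspace maps to zero in $\Eh_k$. This contradicts lemma \ref{max}, ii).
\end{proof}

In the next lemma and in section 3 we use almost purity for fields in the following form, see \cite{sch}, sections 3 and 5. Let $L'$ be a finite Galois extension of a henselian valued field with perfectoid completion. Then there are elements $\varpi$ with $|\varpi|$ arbitrarily close to $1$ for which one can find integers $a_i , b_i$ of $L'$ with
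\begin{equation} \label{almost}
\textstyle \varpi x = \sum_i a_i \Tr (b_i x) \quad \mbox{for all} \; x \in L' \; .
\end{equation}
In particular there are elements of trace $1$ whose absolute value is arbitrarily close to $1$.

\begin{lemma} \label{ax}
Let $L$ be the completion of $\C_p (X)$ at a component $C$ of $\eX_k$, and let $w \in \oL$ satisfy $|w| \le 1$ and $|\sigma w - w| < p^{-\kappa_n}$ for all $\sigma \in \Gal (\oL / L)$. Then the reduction of $w^{p^n}$ lies in $k (C)$.
\end{lemma}

\begin{proof}
Let $T$ be a unit which is an \'etale coordinate at the generic point of $C$. The field $L_{\infty} = L (T^{1/p^{\infty}})$ has perfectoid completion, and the $T^c$ with $c \in \Z [1/p] \cap [0,1)$ form an orthonormal basis over $L$. In a finite Galois extension of $L_{\infty}$ containing $w$ choose $a$ of trace $1$ with $|a|$ close to $1$. Then $w' = \Tr (a w)$ satisfies $|w' - w| < p^{-\kappa_n}$, so we may replace $w$ by $w' = \sum w_c T^c$. If $c \notin p^{-n} \Z$, a topological generator of $\Gal (L_{\infty} / L)$ multiplies $T^c$ by a root of unity $\zeta$ with $|\zeta - 1| \ge p^{-\kappa_n}$. Hence $|w_c| < 1$ for these $c$.
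\end{proof}

\begin{cor}
Let $\Eh$ and $\Eh'$ be $n$-semistable of degree zero and of rank $r$, and let $x \in X(\C_p)$.

i) If $\Eh$ and $\Eh'$ are isomorphic modulo $p^a$ with $a > (r-1) \kappa_n$, then the representations of $\pi_1 (X,x)$ on $E_x$ and $E'_x$ have invariant lattices which are isomorphic as representations modulo $p^{a - (r-1) \kappa_n}$.

ii) Assume that $\eX$, $\Eh$ and $\Eh'$ are defined over a finite extension of $\Q_p$ of ramification index $e$, where $e (r-1) < p^n (p-1)$. If $\Eh_k \cong \Eh'_k$, then the semisimplified residual representations of $E$ and $E'$ are isomorphic.
\end{cor}

\begin{proof}
For i) combine theorem \ref{main}, lemma \ref{cong}, (P1) and (P2). Part ii) is the case $a = 1/e$.
\end{proof}

\section{Galois invariant norms}
Let $L$ be a complete discretely valued extension of $\Q_p$. By a norm on $\oL^r$ we mean an ultrametric norm which is equivalent to the maximum norm. It is {\it invariant} if $\Gal (\oL / L)$ acts by isometries. A basis $b_1 , \ldots , b_r$ is called {\it $\eps$-orthonormal} if
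\[
\textstyle p^{-\eps} \max |x_i| \le | \sum x_i b_i | \le \max |x_i| \quad \mbox{for all} \; x_i \in \oL \; .
\]

\begin{lemma} \label{desc}
i) There is a constant $C_0$ depending only on $r$ such that, for every $L$ and every invariant norm on $\oL^r$, each basis of the unit ball of $L^r$ is $C_0$-orthonormal.

ii) Let $b \ge 2$, and let $L^0$ be the completion of $\Q_p (\mu_{p^b}) (T)$ for a Gauss norm with $|T| \in p^{\Q}$. Assume that $L$ is finite over $L^0$ and put $L_m = L (\mu_{p^{b+m}} , T^{1/p^m})$. Then there is a constant $C$ such that, for every invariant norm on $\oL^r$ and every $m \ge 0$, each basis of the unit ball of $L^r_m$ is $C p^{-m}$-orthonormal.

iii) In the situation of ii) there is a constant $C$ such that all $y \in \oL$ satisfy
\[
\dist (y , L_m) \le p^{C p^{-m}} \max_{\sigma \in \Gal (\oL / L)} |\sigma y - y| \; .
\]
\end{lemma}

\begin{proof}
Let $L' \subset L''$ be Galois extensions of $L$ with $L'/L$ finite. A norm on $L'^j$ has an orthogonal basis and thereby extends to $L''^j$. Assume that for some $\theta \ge 1$ all extensions of invariant norms satisfy
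\begin{equation} \label{star}
\dist (w , L'^j) \le \theta^j \max_{\sigma \in \Gal (L''/L)} |\sigma w - w| \quad \mbox{for} \; w \in L''^j \; .
\end{equation}
Let $| \; |$ be any invariant norm on $L''^r$, and let $| \; |' \ge | \; |$ be the extension of its restriction to $L'^r$. We claim that $| \; |' \le \theta^{r(r-1)/2} | \; |$. By induction on $r$ it suffices to consider $x = e + w$, where $e$ is the last standard basis vector and $w \in L''^{r-1}$. For $w' \in L'^{r-1}$ we have
\[
|x|' \le \max (|e + w'| , |w - w'|') \le \max (|x| , |w - w'|') \; .
\]
Moreover $|\sigma w - w| = |\sigma x - x| \le |x|$. The claim now follows from the induction hypothesis and \eqref{star}. In passing from an orthogonal basis of $L'^r$ to a basis of its unit ball one loses at most the valuation of a uniformizer of $L'$.

i) By Ax's theorem \cite{ax} we have $\dist (y , L) \le p^{p/(p-1)^2} \max |\sigma y - y|$ for $y \in \oL$. So \eqref{star} holds for $L' = L$ and $L'' = \oL$ with $\theta = p^2$.

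ii) Put $L_{\infty} = \bigcup L_m$. Assume first that $L = L^0$. We show that $\theta = p^{2 \kappa_m}$ satisfies
\begin{equation} \label{tate}
\dist (y , L_m) \le \theta \max_{\sigma} \dist (\sigma y - y , L_m) \quad \mbox{for} \; y \in L_{\infty} \; .
\end{equation}
Write $K_j = \Q_p (\mu_{p^{b+j}})$. There is an orthogonal decomposition $y = \sum y_c T^c$ with $c \in \Z [1/p] \cap [0,1)$ and $y_c \in L K_{\infty}$. The terms with $c \notin p^{-m} \Z$ are estimated as in lemma \ref{ax}. For the others we use the automorphism $\tau$ which fixes all $T^c$ and raises $p$-power roots of unity to the power $1 + p^b$. The norm on $L K_{\infty} = L \otimes_{K_0} K_{\infty}$ is the tensor product norm. Using an orthogonal basis of $L$ over $K_0$ we are reduced to proving $\dist (y , K_m) \le \theta \, \dist (\tau y - y , K_m)$ for $y \in K_{\infty}$.

There is a $\tau$-stable decomposition
\[
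\eo_{K_{\infty}} = \eo_{K_m} \oplus \bigoplus_{j > m} N_j \; , \quad N_j = \bigoplus_{i=1}^{p-1} \eo_{K_{j-1}} \zeta^i_{p^{b+j}} \; .
\]
Fix $j > m$ and put $t = \zeta_{p^j} - 1 \in K_{j-1}$ and $q = p^{j-1}$, so that $|t^q| = |\zeta_p - 1|$. The element $\tau$ acts trivially on $\eo_{K_j} / t$ and $\tau t \equiv t$ modulo $t^2$. Hence $\tau - 1$ maps $t^a N_j$ into $t^{a+1} N_j$ for all $a \in \Z$. Consequently $Q = \sum_{i=1}^q \binom{q}{i} (\tau - 1)^{i-1}$ maps $t^a N_j$ into $t^{a+q-1} N_j$. On the other hand $Q (\tau - 1) = \tau^q - 1$ is $\zeta_p - 1$ times an $\eo_{K_{j-1}}$-linear automorphism of $N_j$. So for $y \in N_j [1/p]$ the relation $(\tau - 1) y \in t^a N_j$ implies $y \in t^{a-1} N_j$. The element $\zeta_{p^{m+1}} - 1$ of $K_m$ is a positive power of $t$ up to a unit. Hence the same implication holds for it in place of $t$, for all $j > m$ at once. This proves \eqref{tate}.

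An invariant norm on $L^j_m$ has an orthogonal basis $e_1 , \ldots , e_j$ which arises from the standard basis by a unipotent triangular matrix. Then $\sigma e_l = e_l + \sum_{i < l} c_{li} e_i$ with $c_{li} \in L_m$ and $|c_{li} e_i| \le |e_l|$. The $i$-th coordinate of $\sigma w - w$ is $\sigma w_i - w_i + \sum_{l > i} c_{li} \sigma w_l$. By descending induction on $i$, \eqref{tate} gives \eqref{star} for $L_m \subset L_{\infty}$. Hence the unit ball of $L^r_m$ generates the unit ball of $L^r_{\infty}$ up to a factor of valuation $O(p^{-m})$.

Now let $L$ be finite over $L^0$. By i) we may disregard finitely many $m$. Replacing $L^0$ and $L$ by $L^0_{m_0}$ and $L_{m_0}$ we can therefore assume that $L$ is linearly disjoint from $L^0_{\infty}$. Viewing $L^r$ as a vector space over $L^0$, we obtain the same conclusion for $L$. Finally $L_{\infty}$ has perfectoid completion. By \eqref{almost} and the invariance of the norm, the unit ball of $L^r_{\infty}$ generates that of $\oL^r$ up to factors of arbitrarily small valuation.

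iii) We may assume that $s = \max |\sigma y - y|$ is positive. Apply ii) to the invariant norm $\max (s^{-1} |x_1 - y x_2| , |x_2|)$ on $\oL^2$. Since $(y,1)$ has norm one, the unit ball of $L^2_m$ contains a vector with $|x_2| \ge p^{-C p^{-m}}$. Then $x_1 / x_2$ approximates $y$ as required.
\end{proof}

\section{Existence of the parallel transport}
\begin{theorem} \label{exist}
Every semistable vector bundle of degree zero on $X_{\C_p}$ lies in $\eB^0_X$.
\end{theorem}

We will equip a stable bundle with a Galois invariant metric for which negative twists have no approximate sections. Then we show that the Frobenius twists of such a metrized bundle fall into finitely many classes, up to a small error.

In this section $\eX$ denotes a projective semistable model over the ring of integers $\eo_K$ of a finite extension $K$ of $\Q_p$, with uniformizer $\pi$. Let $F$ be its function field and $\oF \supset \oQ_p$ an algebraic closure. Let $\Sigma$ be the set of absolute values $v$ of $\oF$ which extend that of $K$ and lie over a generic point of the special fibre. The letter $P$ denotes a closed point of $\eX$. Let $A_P$ be the integral closure of $\Oh_{\eX , P}$ in $\oF$, and let $\Sigma_P \subset \Sigma$ consist of the $v$ over the irreducible components through $P$. By normality an element $f$ of $A_P [1/p]$ lies in $A_P$ if $|f|_v \le 1$ on $\Sigma_P$. It is a unit of $A_P$ if $|f - 1|_v < 1$ on $\Sigma_P$.

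Fix a finite morphism $z : \eX \to \Pa^1_{\eo_K}$ and let $\Oh(1)$ be the pullback of $\Oh (\infty)$. It is generated at $P$ by $u_P$, where $u_P = z$ if $z (P) = \infty$ and $u_P = 1$ otherwise. Note that $|z|_v = 1$ on $\Sigma$, and that the modules $u^d_P A_P$ are defined for all $d \in \Q$.

Let $K'/K$ be finite and let $E$ be a vector bundle on $X_{K'}$. We write $\oE$ for its fibre over $\oF$, and $E_P \subset \oE$ for its sections over $A_P [1/p]$. A {\it metric} on $E$ is a family of norms $| \; |_v$ on $\oE$, one for each $v \in \Sigma$, with $|\sigma s|_{\sigma v} = |s|_v$ for all $\sigma \in \Gal (\oF / F K')$. For a rational number $d > 0$ consider the following property.
\begin{enumerate}
\item[$(N_d)$] For every $s \in \oE$ and every family of elements $s_P \in u^{-d}_P E_P$ with finitely many distinct members we have
\[
\sup_{v \in \Sigma} |s|_v \le \sup_P \sup_{v \in \Sigma_P} |s - s_P|_v \; .
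\]
\end{enumerate}
By invariance these suprema are maxima over finite sets which do not depend on the metric.

We will use the following maximum principle. Let $\Nh$ be a lattice which is trivial on all components contracted by $\eY \to \eX$. Then an element of $E_P$ which is integral for $\Nh$ at all $v \in \Sigma_P$ is a section of $\Nh$ along the whole fibre over $P$. For otherwise some multiple by $p^t$ with $t > 0$ would be a section with non-zero reduction. But this reduction is constant on the contracted components and zero on the others, and $\eY_k$ is connected.

It follows that a metric defined by a lattice with trivial special fibre has property $(N_d)$ for all $d > 0$. Indeed, if the inequality fails, scale so that its left side is $1$. Then the $s_P$ reduce to a non-zero section of $\Oh (-d)^r$ on a component which is finite over $\Pa^1_k$, and this is impossible.

\begin{lemma} \label{bounded}
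Let $z : \eY \to \Pa^1_{\eo_K}$ be finite and fix a Hilbert polynomial. Consider the $\eo_{K'}$-flat coherent sheaves $\Fh$ on $\eY \otimes \eo_{K'}$, for finite extensions $K'/K$, which have this Hilbert polynomial and satisfy $H^0 (\Fh_k (-1)) = 0$. They are all pulled back from one flat family over an $\eo_K$-scheme of finite type, all of whose fibres satisfy the same vanishing condition. For $K' = K$ the sheaves $\Fh / p$ fall into finitely many isomorphism classes.
\end{lemma}

\begin{proof}
We have $z_* \Fh_k = \bigoplus \Oh (a_i)$ with $a_i \le 0$, where the number and the sum of the $a_i$ are fixed. Hence there are fixed integers $A$ and $B$ such that $\Fh$ is a quotient of $\Oh (-A)^B$. Take the open part of the Quot scheme on which the vanishing condition holds. It has finitely many points over the finite ring $\eo_K / p$.
\end{proof}

\begin{prop} \label{apriori}
Let $\Eh$ be a vector bundle of rank $r$ on $\eX_{\eo}$ whose generic fibre is stable of degree zero, and put $M = r! \, (g + \deg z)$. There is an integer $c \ge 1$ with the following property. Let $K'/K$ be finite, let $\Eh'$ be a vector bundle on $\eX \otimes \eo_{K'}$ which is isomorphic to $\Eh$ over $\eo / p^c$, and let $\| \; \|_v$ be the metric it defines. Let $| \; |_v$ be a metric on $E'$ such that $E'$ and $E'^{\otimes M}$ have property $(N_1)$ and $\sup_{s,v} |s|_v / \| s \|_v = 1$. Then $| \; |_v \ge p^{-c} \| \; \|_v$ for all $v \in \Sigma$.
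\end{prop}

\begin{proof}
Suppose that for each $c = i$ there is a counterexample $(K_i , \Eh_i , | \; |)$. Let $\Fh_i$ be the reflexive sheaf on $\eX \otimes \eo_{K_i}$ of local sections of $E_i$ with $|s|_v \le 1$. We have $\Eh_i \subset \Fh_i$ and $\Eh_i \not\subset p \Fh_i$. By lemma \ref{desc}, i) the bases of $\Fh_i$ at the generic points of the special fibre are $C_0$-orthonormal. A section of $\Fh_i (-1)$ modulo a uniformizer $\pi_i$ of $K_i$ has local lifts $s_P$, and by weak approximation there is an $s$ with $|s - s_P|_v \le |\pi_i|$ on every $\Sigma_P$. By $(N_1)$ the section is zero. So lemma \ref{bounded} applies to the $\Fh_i$.

Fix a non-principal ultrafilter on the set of indices, to which the words ``almost all'' will refer. Let $R$ be the quotient of the ultrapower $R_0$ of $\eo$ by $\bigcap p^N R_0$. It is a $p$-adically complete valuation ring with quotient field $\Omega = R [1/p] \supset \C_p$, and $R / p^N$ is the ultrapower of $\eo / p^N$. By lemma \ref{bounded} the $\Fh_i$ define a flat, finitely presented sheaf $\Fh$ on $\eX_R$. Its generic fibre $\Fh_{\Omega}$ has no torsion because $H^0 (\Fh_{\Omega} (-1)) = 0$. So it is a vector bundle of rank $r$ and degree zero. Homomorphisms from $\Eh$ to a flat family are represented by an affine scheme of finite presentation over the base. Hence the maps $\Eh / p^i \to \Fh_i \otimes \eo / p^i$ define compatible maps over all $R / p^N$, and thus a map $\iota : \Eh_R \to \Fh$. It is non-zero modulo $p$.

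We claim that $\Fh_{\Omega}$ is semistable. Otherwise some $\bigwedge^j \Fh_{\Omega}$ contains a line bundle of positive degree. Then $\Fh^{\otimes M}_{\Omega}$ contains a line bundle of degree at least $g + \deg z$. So there is a section $s$ of $\Fh^{\otimes M} (-1)$ with non-zero generic fibre. For some $N_0$ its germ at a generic point of the special fibre, where $\Fh$ is free, is non-zero modulo $p^{N_0}$. Let $N > N_0 + M C_0$. Modulo $p^N$ the section $s$ comes from sections $s_i$ of $\Fh^{\otimes M}_i (-1) \otimes \oZ_p / p^N$ for almost all $i$. The non-vanishing of the germ amounts to the non-vanishing of one of finitely many coefficients, so it holds for almost all $s_i$ as well. Applying $(N_1)$ to local lifts of such an $s_i$ we get $p^{-N_0 - M C_0} \le p^{-N}$, a contradiction.

Since $E$ is stable, $\iota_{\Omega}$ is an isomorphism. Hence there is a map $\psi : \Fh \to \Eh_R$ with $\psi \iota = p^{N_1}$ for some $N_1$. Reading this modulo $p^{N_1 + 1}$ we find for almost all $i$ that $p^{N_1} \Fh_i \subset \Eh_i$ at the generic points of the special fibre. Then $| \; |_v \ge p^{-N_1 - C_0} \| \; \|_v$, which for large $i$ contradicts our assumption.
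\end{proof}

Let us call the pair $(K , \eX)$ {\it adapted} if the following two conditions hold. For some $b \ge 2$ the field $K$ contains $\mu_{p^b}$, and $K_m = K (\mu_{p^{b+m}})$ is totally ramified of degree $p^m$ over $K$ for all $m$. The model $\eX$ is covered by open sets which are \'etale over $\eo_K [T,T'] / (T T' - \pi)$. Both can be achieved by enlarging $K$ and resolving the double points of $\eX$.

\begin{prop} \label{frob}
Let $(K , \eX)$ be adapted and let $E$ be a vector bundle of degree zero on $X_K$. If $E$ has a metric with property $(N_d)$ for all $d > 0$, then $E_{\C_p}$ lies in $\eB^0_X$.
\end{prop}

\begin{proof}
Let $r$ be the rank. We write $O(\eps)$ for quantities bounded by $\eps$ times a constant depending only on $r$. Fix $\eps > 0$ so small that all such quantities below are less than $1/2$. For matrices over $\oF$ and a given $v$, we let $\| x \|$ be the maximum norm and write $x \approx y$ if $\| x - y \| \le p^{-1 + O(\eps)}$. If $\| x \|$ and $\| y \|$ are at most $p^{O(\eps) / p^n}$, then
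\begin{equation} \label{rules}
\Phi^n (x \pm y) \approx \Phi^n (x) \pm \Phi^n (y) \quad \mbox{and} \quad \Phi^n (x y) \approx \Phi^n (x) \Phi^n (y) \; .
\end{equation}
By $\Phi^{-n} (x)$ we denote any matrix of $p^n$-th roots of the entries of $x$.

{\it Step 1.} There is a finite Galois extension $F'/F$ with the following property. For every $n \ge 0$ there are a basis $b_0$ of $\oE$ and bases $b_P$ of the $E_P$, all but finitely many of them equal to $b_0$, which are $\eps p^{-n}$-orthonormal and whose members $s$ satisfy
\begin{equation} \label{equi}
|\sigma s - s|_v \le p^{-1/p^n} \quad \mbox{for all} \; \sigma \in \Gal (\oF / F') \; .
\end{equation}
Here $v \in \Sigma$ for $b_0$ and $v \in \Sigma_P$ for $b_P$.

To see this, fix finitely many charts as above and consider one containing $P$. Let $\pi_m$ be a uniformizer of $K_m$. Let $R_m$ be the base change of $\Oh_{\eX,P}$ to $\eo_{K_m} [u,u'] / (u u' - \pi_m)$ along $T = u^{p^m}$, $T' = \pi \pi_m^{-p^m} u'^{p^m}$. This is a regular ring which is finite over $\Oh_{\eX,P}$ and radicial over the special fibre. So it is local, with quotient field $F_m = F (\mu_{p^{b+m}} , T^{1/p^m})$. The sections of $E$ over $R_m [1/p]$ of norm $\le 1$ on $\Sigma_P$ form a reflexive, hence free, $R_m$-module. Let $b_P$ be a basis. By lemma \ref{desc}, ii) it is $C p^{-m}$-orthonormal, with $C \ge 1$ independent of $P$ and $m$. Fix $h$ with $C p^{-h} \le \eps$ and take $m = n + h$.

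Let $\Lambda$ be the localization of this module at a generic point of the special fibre. The $p$-group $\Gal (F_m / F)$ acts trivially on the residue field there, and $\pi_m$ is a uniformizer. A full flag in $E \otimes F$ filters $\Lambda$ with fractional ideals as quotients. Hence $(\sigma - 1)^r$ maps $\pi^a_m \Lambda$ into $\pi^{a+1}_m \Lambda$ for all $\sigma$ and $a$. Fix $l$ with $p^l \ge r e p^h$, where $e$ is the absolute ramification index of $K$. Since $\sigma^{p^l} - 1 \equiv (\sigma - 1)^{p^l}$ modulo $p$, all $\sigma^{p^l}$ act trivially on $\Lambda / \pi_m^{e p^h}$. These elements generate $\Gal (F_m / F_m \cap F_l)$, and $|\pi_m|^{e p^h} = p^{-1/p^n}$. So \eqref{equi} holds if $F' \supset F_l$.

The basis $b_0$ is obtained in the same way from the semilocal ring of the generic points of the special fibre. Here one uses a function $T_0 \in F$ which at each of them is a unit whose reduction is not a $p$-th power, and we choose $C$ large enough for $T_0$ too. For all but finitely many $P$ it is a basis of $E_P$, and there we replace $b_P$ by $b_0$. Let $F'$ be the compositum of the finitely many fields $F_l$. It does not depend on $n$.

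{\it Step 2.} We represent the $n$-th Frobenius twist by a sheaf on a fixed curve. Write $b_P = b_0 g_P$. On $\Sigma_P$ we have $\| g_P^{\pm 1} \| \le p^{\eps / p^n}$. By \eqref{rules} and \eqref{equi} we get $\sigma \Phi^n (g_P) \approx \Phi^n (g_P)$ for $\sigma \in \Gal (\oF / F')$. Apply lemma \ref{desc}, iii) with $T = T_0$ to the completions of $F'$, and use weak approximation. This gives a finite extension $F''$ of $F'$, independent of $n$, and matrices $y_P \in \GL_r (F'')$ with $y_P \approx \Phi^n (g_P)$ on $\Sigma_P$. We take $y_P = 1$ if $g_P = 1$.

For $x \in \oF^r$ and $v \in \Sigma$ put $|x|'_v = |b_0 \Phi^{-n} (x)|_v^{p^n}$. The ambiguity of $\Phi^{-n}$ and its failure to be additive have relative size at most $p^{-1/p^n}$, while $b_0$ is $\eps p^{-n}$-orthonormal. Hence $| \; |'_v$ is a well defined norm with $p^{-\eps} \| x \| \le |x|'_v \le \| x \|$. Let $\eY$ be the normalization of $\eX$ in $F''$ and put $B_P = A_P \cap F''$. Each closed point of $X_K$ specializes to exactly one $P$. So there is a reflexive sheaf $\Fh_n$ on $\eY$ whose semilocal stalks are
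\[
\Fh_{n,P} = \{ x \in y_P B_P [1/p]^r : |x|'_v \le 1 \; \mbox{for all} \; v \in \Sigma_P \} \; .
\]

Its generic fibre has degree zero. Namely, for $f \in \oF^*$ let $\nu_P (f)$ be the degree of the part of its divisor which specializes to $P$, computed on a finite cover of $X_K$ and divided by the degree of the cover. If $|f - 1|_v < 1$ on $\Sigma_P$, then $\nu_P (f) = 0$. For this one takes the norm to $F$ and intersects its divisor with the special fibre at $P$. Hence $\nu_P (\det y_P) = p^n \nu_P (\det g_P)$, and $\sum_P \nu_P (\det g_P) = - \deg E = 0$.

Next we show that $H^0 (\Fh_n (-1) / \pi) = 0$. A section has local lifts $x_P = u_P^{-1} y_P \xi_P$ with $\xi_P \in B_P [1/p]^r$, and there is an $x \in F''^r$ with $|x - x_P|'_v \le |\pi|$ on every $\Sigma_P$. Put
\[
s = b_0 \Phi^{-n} (x) \quad \mbox{and} \quad s_P = u_P^{-1/p^n} b_P \Phi^{-n} (\xi_P) \; .
\]
Then $s - s_P = b_0 w$ with $\Phi^n (w) \approx x - x_P$. As $|\pi| \ge p^{-1/2}$, this gives $|s - s_P|_v^{p^n} \le |\pi|$. By $(N_{1/p^n})$ we get $|x|'_v \le |\pi|$ for all $v$, so the section is zero.

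{\it Step 3.} By lemma \ref{bounded} there are $n < n'$ with $\Fh_n / p \cong \Fh_{n'} / p$. We mark the bases and matrices belonging to $n'$ with a prime. Lift the isomorphism at the generic points of the special fibre to a matrix $a$ over $F''$. There is a constant $\varpi \in F'$ of valuation $O(\eps)$ such that the columns of $\varpi y_P$ lie in $\Fh_{n,P}$. Lifting their images to $\Fh_{n',P}$ we obtain a matrix $a_P$ over $B_P [1/p]$ with $a y_P \approx y'_P a_P$ on $\Sigma_P$. The inverse isomorphism yields approximate inverses of $a$ and $a_P$. Therefore $a_P$ is invertible over $B_P [1/p]$, and $a^{\pm 1}$ and $a_P^{\pm 1}$ have norm at most $p^{O(\eps)}$.

Write $b_0 = b'_0 w_0$ and $b_P = b'_P w_P$, so that $w_0 g_P = g'_P w_P$. Replace $a$ by $a \Phi^n (w_0)^{-1}$ and $a_P$ by $a_P \Phi^n (w_P)^{-1}$. Put $f = n' - n$, $q = p^f$ and $h_P = \Phi^n (g'_P)$. By \eqref{rules} we now have $a \in \GL_r (\oF)$ and $a_P \in \GL_r (A_P [1/p])$ with the same type of bound as before, and
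\begin{equation} \label{period}
a h_P \approx \Phi^f (h_P) a_P \; , \quad \| h_P^{\pm 1} \| \le p^{O(\eps) / q} \quad \mbox{on} \; \Sigma_P \; .
\end{equation}
Only finitely many distinct matrices $a_P$ are needed.

{\it Step 4.} Consider the equation $\Phi^f (x) = a x$ for $r \times r$ matrices. It defines a finite scheme, and every solution satisfies $\| x \| \le p^{O(\eps)/q}$. Call a solution {\it fundamental} at $v$ if $|\det x|_v^{q-1} = |\det a|_v$. Then also $\| x^{-1} \| \le p^{O(\eps)/q}$.

Fundamental solutions exist at every $v$. Indeed, the tilt of the completion of $\oF$ at $v$ is algebraically closed. Choose a matrix $a^{\flat}$ over it with $(a^{\flat})^{\sharp} \approx a$. By Lang's theorem there is an invertible $x^{\flat}$ with $\Phi^f (x^{\flat}) = a^{\flat} x^{\flat}$. The map $x \mapsto a^{-1} \Phi^f (x)$ is a contraction of a ball of radius $p^{-1 + O(\eps)}$ around $(x^{\flat})^{\sharp}$, and its fixed point is fundamental.

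The same applies to $\Phi^f (x) = a_P x$, whose solutions have entries in $A_P [1/p]$. For such a solution we have $(\det x)^q \approx \det a_P \det x$. Hence $\eta = (\det x)^{q-1} / \det a_P$ satisfies $\eta^2 \approx \eta$. So $\eta$ lies in $A_P$, and its reduction is locally constant with values $0$ and $1$.

Let $\eZ$ be the normalization of $\eX$ in a finite extension of $F$ over which the bases, the solutions $x$ of all these equations and the $\Phi^{-n} (x)$ are defined. For every irreducible component $D$ of its special fibre choose $v \in \Sigma$ over $D$ and a solution $x_D$ for $a$ which is fundamental at $v$. For every closed point $Q$ of $\eZ$, lying over $P$, choose a solution $x_Q$ for $a_P$ which is fundamental on one irreducible component through $Q$. Then $\eta$ is a unit at $Q$. Hence $x_Q$ is fundamental on all irreducible components through $Q$ and invertible over $\Oh_{\eZ,Q} [1/p]$. The matrix $\Phi^{-n} (x_Q)$ is invertible over this ring as well, since $\det \Phi^{-n} (x_Q)^{p^n} / \det x_Q \approx 1$.

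Let $Q \in D$ and put $w = x_D^{-1} h_P x_Q$. By \eqref{rules} and \eqref{period} we have $\Phi^f (w^{\pm 1}) \approx w^{\pm 1}$ at $v$. Thus $w$ is integral at $v$, with reduction in $\GL_r (\F_q)$. The transition matrix $w'$ between the bases
\[
b'_0 \Phi^{-n} (x_D) \quad \mbox{and} \quad b'_P \Phi^{-n} (x_Q)
\]
satisfies $\Phi^n (w') \approx w$. So it is also integral at $v$, with constant invertible reduction. The bases on the left therefore define a reflexive extension of $E$ to $\eZ$ which at each $Q$ is free with the basis on the right, and whose restriction to each $D$ is trivial. Extending scalars from the field of constants of $\eZ$ to $\oQ_p$, and passing to a semistable model, we obtain a flat lattice in $E_{\C_p}$.
\end{proof}

\begin{proof} {\bf of theorem \ref{exist}}
An extension of two bundles with flat lattices has a flat lattice, because the extension class becomes integral after rescaling one of the lattices. So we may assume that $E$ is stable. By \cite{dw1}, theorem 5, it extends to a vector bundle $\Eh$ on $\eX_{\eo}$ for some semistable model $\eX$.

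Assume first that $\Eh$ is defined over $\oZ_p$. Then we may suppose that $(K , \eX)$ is adapted and that $\Eh$ is defined over $\eo_K$. For rational $d > 0$ put
\[
H_d = \bigcap_P u^d_P \, \Eh^{\vee} \otimes A_P \subset \oE^{\vee} \quad \mbox{and} \quad |s|_{d,v} = \sup_{t \in H_d} | \langle t , s \rangle |_v \; .
\]
We have $H_d \neq 0$. To see this, let $\xi$ be the dual of the tautological bundle on the bundle of lines in $E^{\vee}$, and let $\phi$ be the class of a fibre. By semistability $\xi + c \phi$ is ample for every rational $c > 0$, see \cite{mi}, theorem 3.1. Intersecting $r-1$ general divisors in multiples of this class gives a finite cover $Y \to X$ on which $E^{\vee}$ contains a line bundle $N$ of degree $-(r-1) c \deg (Y/X)$. For small $c$ the twist $N(d)$ has positive degree. So some power of it has a non-zero section. A root of this section, multiplied by a power of $p$, lies in $H_d$.

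The span of $H_d$ is Galois stable, so it comes from a subbundle $S \neq 0$ of $E^{\vee}$. Taking the determinant of elements of $H_d$ we get $\deg S \ge - r d \deg z$. For small $d$ stability forces $S = E^{\vee}$, and then $| \; |_{d,v}$ is a metric. Scaling a non-zero element of $H_d$ to have maximal norm $1$ shows that $\sup |s|_{d,v} / \| s \|_v = 1$. Pairing with elements of $H_d$, and using that the trivial line bundle has all properties $(N_{d'})$, we see that this metric has $(N_{d'})$ for $d' > d$. In the same way its $M$-th tensor power has $(N_1)$ if $M d < 1$. By proposition \ref{apriori} the metrics $| \; |_{d,v}$ are bounded below independently of $d$. They decrease as $d$ tends to zero. Their limit is thus a metric, and it has $(N_{d'})$ for all $d' > 0$. Now proposition \ref{frob} applies.

In general, regard $\Eh$ as an $\eo$-valued point of a Quot scheme over $\eo_K$ and approximate it by $\oZ_p$-valued points. Let $c$ be the constant of proposition \ref{apriori}. Since stability is an open condition, we find a bundle $\Eh'$ over $\oZ_p$ which has stable generic fibre and is isomorphic to $\Eh$ modulo $p^{c+1}$. By the first case lemma \ref{max}, ii) provides a Galois invariant lattice $\Nh$ in $E'$ with trivial special fibre. It descends to a finite extension $K'$ and defines a metric all of whose tensor powers have $(N_1)$. By proposition \ref{apriori} we can rescale $\Nh$ so that $p^c \Eh' \subset \Nh \subset \Eh'$ holds at all $v \in \Sigma$. The maximum principle, applied to $\Nh^{\vee} \otimes \Eh'$ and to its dual, shows that these inclusions hold everywhere. Hence $\delta (\Eh') \le c$, and $E$ lies in $\eB^0_X$ by lemma \ref{cong}.
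\end{proof}

\section{Vector bundles with maximal denominators}
We now prove theorem \ref{main}, ii). The case $r = 1$ is trivial.

\begin{prop} \label{ranktwo}
For all $n \ge 0$ and $2 \le r \le p$ there is an $n$-semistable bundle $\Gh$ of degree zero and rank $r$ on a smooth model, defined over $\oZ_p$, with $\delta (\Gh) = (r-1) \kappa_n$.
\end{prop}

\begin{proof}
Take an indefinite quaternion division algebra over $\Q$ which is split at $p$, and a geometrically connected Shimura curve for it of sufficiently small level prime to $p$. It has genus $g \ge 2$ and a smooth projective model $\eX$ over $\Z_p$. We put $C = \eX_k$. By \cite{bu}, theorem 4.7, adding a $\Gamma_0 (p)$-structure gives a finite flat morphism $f : \eY \to \eX$ of degree $p+1$ with the following properties. Its generic fibre is \'etale. The curve $\eY_k$ consists of two copies of $C$ meeting transversally in a divisor $\Delta$. On one of them $f$ is the identity, and on the other it is the $k$-linear Frobenius $\varphi : C \to C$.

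The bundle $\Eh = f_* \Oh_{\eY} / \Oh_{\eX}$ has rank $p$ and degree zero, and $\Eh_k = \varphi_* \Oh_C (-\Delta)$. Comparing Euler characteristics gives $\deg \Delta = (p-1)(g-1)$. In particular $\eY_k$ is connected, and hence so is the geometric generic fibre $Y$. The bundle $f_* \Oh_Y$ becomes trivial on the Galois closure of $Y$. By (P3) its transport is therefore the action of paths on functions on the fibres of $f$.

Let $x \in \eX (\eo)$ specialize outside $f(\Delta)$. The fibre of $f$ over $x$ has the algebra $\eo \times B$ with $B = \eo [y] / (h(y))$, where $h$ is monic of degree $p$, and $\Eh_x \cong B$. Since $\eY$ is defined over $\Z_p$ and $d \varphi = 0$, the Jacobian of $f$ along the second copy of $C$ is divisible by $p$. Thus $h'(y) \in p B$. By Lagrange interpolation the characteristic function of a root $y_i$ of $h$ has norm $|h'(y_i)|^{-1} \ge p$ in $E_x$. The characteristic function of the remaining point of the fibre has norm $1$. As $\pi_1 (X,x)$ permutes the fibre transitively, we get
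\begin{equation} \label{stein}
\delta (\Eh) \ge 1 \; .
\end{equation}

Choose a line bundle $L$ on $C$ with $L^{p-1} \cong \Oh (-\Delta)$. It has degree $1-g$, and $\varphi_* L$ has degree $(p-2)(g-1)$. By a theorem of Hirschowitz \cite{hi}, a bundle of rank $N$ and degree $d$ has for $0 < m < N$ a subbundle of rank $m$ and degree $d'$ with $m d - N d' \le m (N-m)(g-1) + N - 1$. This passes to characteristic $p$ by lifting and the properness of Quot schemes. So $\varphi_* L$ has a subbundle $G$ of rank two and degree $\ge 0$. For $p = 2$ we take $G = \varphi_* L$.

Generically $G$ is spanned by sections $s$ and $u s$ with $u \notin k(C)^p$. Hence multiplication embeds $\Sym^{r-1} G$ into $\varphi_* (L^{r-1})$ for $r \le p$. For $r = p$ the target has the same rank and has degree zero. It follows that $\deg G = 0$ and $\Sym^{p-1} G \cong \Eh_k$. A subsheaf $S \subset \varphi_* (L^{r-1})$ of rank $m \le r$ has a non-zero Wronskian, which gives
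\[
p \deg S \le m (r-1)(1-g) + m (m-1)(g-1) \le 0 \; .
\]
So $\Sym^{r-1} G$ is semistable for $r \le p$.

Lift $G$ to a bundle $\Gh_0$ over a finite unramified extension of $\Z_p$. Then $\Sym^{p-1} \Gh_0$ is isomorphic to $\Eh$ modulo $p$. The norm of the $j$-th symmetric power of a linear map is the $j$-th power of its norm. If $\delta (\Gh_0) < \kappa_0$, then $\delta (\Sym^{p-1} \Gh_0) < 1$, and lemma \ref{cong} contradicts \eqref{stein}. Hence $\delta (\Gh_0) \ge \kappa_0$.

To treat general $n$, note that every vector bundle on $C$ becomes a Frobenius pullback on a finite separable cover $\beta : C' \to C$. Indeed, a rational trivialization defines a connection with vanishing $p$-curvature and with poles bounded by some divisor $D$. By Krasner's lemma and weak approximation there is a cover of degree $p$ which over each point of $D$ has the local form $t = y^p + y^M$, with $M$ large and prime to $p$. Its ramification divisor is at least $\beta^* D$. So the pullback of the connection is regular, and Cartier descent applies.

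Repeating this we obtain a separable $\beta$ and a bundle $G_n$ on $C'$ with $\Fr^{n*} G_n \cong \beta^* G$. The normal sheaf of $\beta$ has finite support, so that $\beta$ lifts to a finite morphism $\beta : \eX' \to \eX$ of smooth curves over a finite unramified extension of $\Z_p$. Let $\Gh_n$ be a lift of $G_n$ over such an extension. Separable pullback preserves semistability, so $\Sym^{r-1} \Gh_n$ is $n$-semistable of degree zero for $r \le p$. If $\delta (\Gh_n) < \kappa_n$, then lemma \ref{cong} with $i = n$ and $a = 1$ gives $\delta (\Gh_0) = \delta (\beta^* \Gh_0) < \kappa_0$, which is false. By theorem \ref{main}, i) we conclude that $\delta (\Gh_n) = \kappa_n$. Now take $\Gh = \Sym^{r-1} \Gh_n$.
\end{proof}

For arbitrary $r$ we arrange $r-1$ copies of the rank two example in such a way that their denominators multiply.

\begin{construction} \label{cycle}
\rm
Put $\kappa = \kappa_n$. Let $\Gh$ be the bundle of rank two from proposition \ref{ranktwo}, on a model $\eX$ of a curve $X$. Let $\Nh \subset \Gh$ be the lattice of lemma \ref{max}, ii), on a covering $\alpha : \eY \to \eX$. In the proof of theorem \ref{main}, i) we saw that $P_1 = 0$, that $P_2 - P_1 = \delta(\Gh)$ and that $\varphi_2$ is an isomorphism. Thus $\det \Nh = p^{\kappa} \det \Gh$.

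Choose points $y , y'$ of $Y$ such that the transport $\rho$ along a path from $y$ to $y'$ has norm $p^{\kappa}$. The lattices $\Lambda_y$ in the proof of lemma \ref{max} are locally constant in $y$. So we may assume that the images $x , x'$ are distinct points of $X(\oQ_p)$ over which $\alpha$ is \'etale. Choose $e' \in \Gh_x$ such that $f = p^{\kappa} \rho (e')$ has norm one. Since $p^{\kappa} e'$ lies in $\Nh_y$, the vector $f$ is a primitive vector of $\Nh_{y'}$. Hence $p^{\kappa} e'$ is primitive in $\Nh_y$. In view of the determinant we can complete these vectors to bases with
\begin{equation} \label{frames}
\Gh_x = \langle e , e' \rangle , \quad \Nh_y = \langle e , p^{\kappa} e' \rangle , \quad \Gh_{x'} = \langle f , f' \rangle , \quad \Nh_{y'} = \langle f , p^{\kappa} f' \rangle \; .
\end{equation}
After a small perturbation these bases are defined over $\oZ_p$. By (P2) the trivialization of $\Nh_k$ carries the class of $p^{\kappa} e'$ to the class of $f$.

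Extend the bases to local bases of $\Gh$. Choose small disjoint open discs $B \ni x$ and $B' \ni x'$ over which $\alpha$ splits and on all of whose sheets \eqref{frames} remains valid. This is possible because $\Nh_y$ depends only on $\alpha (y)$. After blowing up $\eX$ and $\eY$ we may assume that these discs and their sheets are residue discs of smooth points. Let $t$ and $t'$ be coordinates identifying $B$ and $B'$ with the open unit disc.

Take copies $X_1 , \ldots , X_{r-1}$ of $X$, and remove the closed discs $|t| \le |p|$ and $|t'| \le |p|$ from each of them. Identify the remaining annulus in $B_j$ with the one in $B'_{j+1}$ by $t t' = p$, where $B'_r$ means $B'_1$. This standard smoothing produces a smooth projective curve $Z$ over a finite extension of $\Q_p$. It has a semistable model $\eZ$ whose special fibre is a cycle of $r-1$ copies of $\eX_k$. Glue copies $Y_j$ of $Y$ in the same way, sheet by sheet, matching the sheet of $y$ in $Y_j$ with the sheet of $y'$ in the next copy. This gives a covering $\eZ' \to \eZ$.

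On $X_j$ and $Y_j$ consider
\[
\Eh = \Oh^{j-1} \oplus \Gh \oplus \Oh^{r-j-1} \quad \mbox{and} \quad \Mh = \bigoplus_{i < j} p^{(i-1) \kappa} \Oh \; \oplus \; p^{(j-1) \kappa} \Nh \; \oplus \bigoplus_{i > j+1} p^{(i-1) \kappa} \Oh \; .
\]
On both annuli $\Eh$ has a basis $\epsilon_1 , \ldots , \epsilon_r$, in which $(\epsilon_j , \epsilon_{j+1})$ is $(e,e')$ on $B_j$ and $(f,f')$ on $B'_j$. Glue by identifying these bases. On every annulus $\Mh$ is spanned by the $p^{(i-1) \kappa} \epsilon_i$, independently of $j$. So we obtain a vector bundle $\Eh$ on $\eZ$ and a lattice $\Mh \subset \Eh$ on $\eZ'$.
\end{construction}

\begin{proof} {\bf of theorem \ref{main}, ii)}
The assertion on smooth models is proposition \ref{ranktwo}. The bundle $\Eh$ of construction \ref{cycle} is $n$-semistable of degree zero. The special fibre of $\Mh$ is trivial on each copy of $\eY_k$, so $\Mh$ is flat. Since finitely generated subgroups of $\GL_r (k)$ are finite, $\Mh_k$ becomes trivial on a connected finite \'etale cover of $\eZ'_k$ which is made of copies of $\eY_k$. This cover lifts to $\eZ'$.

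Let $z$ be a point of $Z$ on the annulus joining $B_{r-1}$ and $B'_1$. In the cover, start at a node over $z$ which belongs to the sheet of $y$. Pass from $y$ to $y'$ through copies of $\eY_k$ with the indices $r-1 , \ldots , 1$. This ends at a node over $z$ again. On the copy with index $j$ the trivialization carries the class of $p^{j \kappa} \epsilon_{j+1}$ to the class of $p^{(j-1) \kappa} \epsilon_j$. Join the points over $z$ which specialize to the first and the last node by an \'etale path. Its image is a closed path $\gamma$ in $Z$, and (P2) gives
\[
\rho_E (\gamma) (p^{(r-1) \kappa} \epsilon_r) \in \epsilon_1 + \emm \Mh \subset \epsilon_1 + \emm \Eh_z \; .
\]
Hence $\| \rho_E (\gamma) \| \ge p^{(r-1) \kappa}$. Equality holds by part i).
\end{proof}

\begin{rem}
For $r > p$ our extremal examples have bad reduction. We have not determined the best exponent for $r > p$ when only smooth models are allowed.
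\end{rem}

\section{Vector bundles of arbitrary slope}
Let $\eB^{\mu}_X$ be the category of bundles of slope $\mu$ with potentially strongly semistable reduction. For $g \ge 1$ and a bundle $E$ of rank $r$ in $\eB^{\mu}_X$, section 4 of \cite{dw2} defines a continuous representation $\rho_{E,x_0}$ on $E_{x_0}$ of a central extension $\Gamma_r$ of $\pi_1 (X , x_0)$ by $\mu_r$. It is obtained from a cyclic ramified cover $\alpha$ of degree $r$ and a line bundle $L_0$ such that $\alpha^* E \otimes L_0$ has degree zero. After identifying the fibres of $L_0$ over $x_0$ with $\C_p$, each $\rho_{E,x_0} (\gamma)$ is a transport of $\alpha^* E \otimes L_0$ between two points over $x_0$.

\begin{theorem}
i) Every semistable vector bundle of slope $\mu$ on $X_{\C_p}$ lies in $\eB^{\mu}_X$.

ii) Let $g \ge 1$ and let $\Eh$ be an $n$-semistable bundle of rank $r$ on $\eX_{\eo}$, with arbitrary degrees on the components. Then its generic fibre $E$ is semistable, and
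\[
(\zeta_{p^{n+1}} - 1)^{r-1} \rho_{E,x_0} (\gamma) (\Eh_{x_0}) \subset \Eh_{x_0} \quad \mbox{for all} \; \gamma \in \Gamma_r \; .
\]
\end{theorem}

\begin{proof}
i) On a cover whose degree is the rank, the bundle can be twisted to a semistable bundle of degree zero. Apply theorem \ref{exist} and \cite{dw2}, corollary 5.

ii) We use a separable variant of \cite{dw2}, lemma 4. By weak approximation there is a monic polynomial of degree $r$ over $\oQ_p (X)$ whose reduction at every component of $\eX_k$ is irreducible and separable. It defines a covering $\beta : \eZ \to \eX$ such that every component of $\eZ_k$ is either contracted or is mapped separably with degree $r$ onto a component of $\eX_k$. Thus $\beta^* \Eh$ is $n$-semistable, and its degrees on the components are divisible by $r$. Using sections through smooth points we find a line bundle $\Lh$ on $\eZ$ such that $\beta^* \Eh \otimes \Lh$ is $n$-semistable of degree zero. In particular $E$ is semistable.

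On a common cover, $\alpha^* E \otimes L_0$ and the generic fibre of $\beta^* \Eh \otimes \Lh$ differ by a line bundle of degree zero. By (P3) we can therefore write $\rho_{E,x_0} (\gamma) = c A$ with $c \in \C_p^*$. Here $A$ is a transport of $\beta^* \Eh \otimes \Lh$ between two points over $x_0$, viewed as an automorphism of $E_{x_0}$ by means of generators of the fibres of $\Lh$. Theorem \ref{main} gives $\| A \| \le p^{(r-1) \kappa_n}$. The determinant of $\beta^* \Eh \otimes \Lh$ is flat, so $|\det A| = 1$. Since $\Gamma_r$ is compact we also have $|\det \rho_{E,x_0} (\gamma)| = 1$. Hence $|c| = 1$, and the assertion follows.
\end{proof}

\end{document}
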